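\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\rl}{r_{\leftarrow}}
\newcommand{\rz}{r^0_{\rightarrow}}
\newcommand{\ro}{r^1_{\rightarrow}}

\title{Interface phases and competitive exclusion\\ for variants of the contact process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
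\maketitle

\begin{abstract}
We consider the two one-dimensional models whose interfaces were studied by Alvarenga and Valesin. For the contact-and-barrier process, we prove that the barrier has a speed for all jump rates, and that the size of the interface has a phase transition at an explicit point. The size has exponential tails on one side of this point, grows linearly on the other, and scales to reflected Brownian motion at the point itself. For the multitype contact process, we allow the two species to have different death rates, and prove exponential tightness, convergence in law of the size, and an invariance principle. We show that a nonzero interface speed decides which species takes over. An expansion of this speed shows that the species with the smaller birth-to-death ratio can drive the other to extinction. This disproves a conjecture of Neuhauser in dimension one.
\end{abstract}

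\section{Introduction}

In Harris' contact process \cite{Harris}, particles on $\Z$ die spontaneously and give birth at vacant neighbouring sites. This paper concerns two models in which the leftward growth of such a population meets an obstacle. In the \emph{contact-and-barrier process} of Alvarenga and Valesin \cite{AV}, the obstacle is a random walker that blocks births and destroys the particles it steps on. In Neuhauser's \emph{multitype contact process} \cite{Neuhauser}, it is a second population.

Tightness of the interface and a central limit theorem for its position were proved in \cite{AV}, under a condition on the jump rates in the first model and for equal death rates in the second. Here we assume only that the populations are supercritical. For the barrier, this brings out two further regimes. For the multitype process, it leads to a counterexample to the conjecture that the larger birth-to-death ratio wins.

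\subsection{Definition of the models and main results}

Throughout, $\N=\{1,2,\dots\}$, $W$ is a standard Brownian motion, and $\Rightarrow$ denotes convergence in law, as $n\to\infty$, of processes indexed by $t\ge0$ in the Skorokhod topology.

\subsection*{Classical contact process}

In the contact process with rates $(\lambda,\delta)$, each particle dies at rate $\delta$ and gives birth at each vacant neighbour at rate $\lambda$. We always assume that $\lambda/\delta$ exceeds the critical value $\lambda_c$. If the initially occupied set is $\N$, the leftmost particle has an asymptotic velocity $-\alpha<0$ \cite{Durrett}, and Brownian fluctuations with a variance $\sigma_{\mathrm e}^2>0$ per unit time \cite{GP}.

\subsection*{Contact-and-barrier process}

A barrier at position $B_t$ has on its right a contact process with rates $(\lambda,1)$, in which no birth can occur at $B_t$. The barrier steps left at rate $\rl$. It steps right at rate $\rz$ if the target site is vacant, and at rate $\ro$ if it is occupied, in which case the particle there is removed. We start from the \emph{Heaviside configuration}: $B_0=0$ and $\N$ is occupied.

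Let $\ell_t$ be the position of the leftmost particle. The \emph{size} of the interface is $G_t=\ell_t-B_t$, and its \emph{position} is $i_t=(B_t+\ell_t)/2$. Put
\[
v=\rz-\rl,\qquad \sigma_*^2=\sigma_{\mathrm e}^2+\rz+\rl .
\]

\begin{theorem}[Speed of the barrier]\label{thm:speed}
For all $\rl,\rz,\ro\ge0$ there is a constant $\mathbf B$ such that $B_t/t\to\mathbf B$ almost surely and in $L^1$. If $v\le-\alpha$, then $\mathbf B=v$. If $v>-\alpha$, then
\[
\mathbf B+\alpha\ \ge\ \frac{\lambda}{\lambda+\rz}\,(v+\alpha)\ >\ 0 .
\]
\end{theorem}

\begin{theorem}[Phase transition for the size of the interface]\label{thm:size}
The family $(G_t)_{t\ge0}$ is tight if and only if $v>-\alpha$. More precisely:
\begin{enumerate}
\item[(a)] If $v>-\alpha$, there are $c,C>0$ such that $\PP(G_t>k)\le Ce^{-ck}$ for all $t,k$, and the law of $G_t$ is within $Ce^{-c\sqrt t}$ of a limit law in total variation.
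\item[(b)] If $v=-\alpha$, then $G_{nt}/\sqrt n\Rightarrow\sigma_*|W_t|$.
\item[(c)] If $v<-\alpha$, then $G_t/t\to-\alpha-v$ almost surely.
\end{enumerate}
\end{theorem}

\begin{theorem}[Invariance principle for the interface position]\label{thm:fclt}
If $v>-\alpha$ and the three jump rates are not all zero, then $(i_{nt}-\mathbf Bnt)/\sqrt n\Rightarrow\sigma W_t$ for some $\sigma>0$. If $v<-\alpha$, the same holds with $\mathbf B$ replaced by $(v-\alpha)/2$ and with $\sigma=\sigma_*/2$.
\end{theorem}

\begin{remark}
The speed was obtained in \cite{AV} except when $\ro>\rz$ and $v\le-\alpha$. Tightness and the one-time central limit theorem were proved there assuming either (A1) $\min\{\rz,\ro\}-\rl>-\alpha$, or (A2) $\ro\le\rz$ and $\mathbf B>-\alpha$. By Theorem~\ref{thm:speed}, this implicit hypothesis is equivalent to $v>-\alpha$, and by Theorem~\ref{thm:size} it is necessary for tightness. In particular, the threshold does not depend on $\ro$. At $v=-\alpha$ we do not identify the fluctuations of $i_t$.
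\end{remark}

\subsection*{Multitype contact process}

This process has state space $\{0,1,2\}^\Z$. An individual of type $j\in\{1,2\}$ dies at rate $\delta_j$ and places an offspring of its type at each vacant neighbour at rate $\lambda_j$. We assume $\lambda_1/\delta_1>\lambda_c$ and $\lambda_2/\delta_2>\lambda_c$. The Heaviside configuration has type $2$ on $\N$ and type $1$ elsewhere. For this initial state, let $r_t$ be the rightmost site of type $1$ and $\ell_t$ the leftmost site of type $2$, and put $G_t=\ell_t-r_t$ and $i_t=(r_t+\ell_t)/2$.

\begin{theorem}[Interface for arbitrary rates]\label{thm:multi}
The conclusions of Theorem~\ref{thm:size}(a) hold for the multitype contact process. Moreover, there are $\mu\in\mathbb R$ and $\sigma>0$ such that $i_t/t\to\mu$ almost surely and in $L^1$, and $(i_{nt}-\mu nt)/\sqrt n\Rightarrow\sigma W_t$.
\end{theorem}

\begin{theorem}[The speed decides the winner]\label{thm:winner}
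Suppose that $\mu>0$, and start from any configuration with infinitely many $1$'s. Then almost surely each site is free of type $2$ from some time on, and the process converges in law to the upper invariant measure of type $1$. The symmetric statement holds if $\mu<0$.
\end{theorem}

\begin{theorem}[Expansion of the speed]\label{thm:exp}
Fix $\beta\in\mathbb R$, and let $\mu_N$ be the speed for the rates
\[
(\lambda_1,\delta_1)=\big(N,\;N(\eps+\beta\eps^5)\big),\qquad(\lambda_2,\delta_2)=(1,\eps).
\]
There are $\eps_0,C>0$, depending only on $\beta$, such that for $0<\eps<\eps_0$,
\[
\limsup_{N\to\infty}\Big|\mu_N-\Big(\frac5{192}-\beta\Big)\eps^5\Big|\le C\eps^6 .
\]
\end{theorem}

Taking $0<\beta<5/192$, then $\eps$ small and $N$ large, we obtain the following.

\begin{corollary}
There are rates with $\lambda_c<\lambda_1/\delta_1<\lambda_2/\delta_2$ for which type $1$ drives type $2$ to extinction, in the sense of Theorem~\ref{thm:winner}, from every configuration with infinitely many $1$'s.
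\end{corollary}

\subsection{Interfaces and related work}

When the two species have the same rates, tightness of the interface is due to Valesin \cite{Valesin}, and the invariance principle to Mountford and Valesin \cite{MVal}. Both papers allow finite-range births, which we do not. For $\lambda_1\ne\lambda_2$ and $\delta_1=\delta_2$, the results of \cite{AV} are tightness, without a tail bound, and a one-time central limit theorem.

For equal death rates, Neuhauser \cite{Neuhauser} proved that the larger birth rate wins, and a complete convergence theorem was given in \cite{MBV}. She conjectured that in general the larger ratio $\lambda_j/\delta_j$ wins, as it does in the mean-field equations. Stover \cite{Stover} discusses the conjecture and proves survival of the favoured type under a condition that requires a large advantage. The case of equal ratios and different time scales was studied non-rigorously in \cite{OD}. The Corollary shows that the conjecture is false for nearest-neighbour births on $\Z$. It says nothing about higher dimensions.

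Several ideas below come from earlier work. Resampling the graphical construction to the right of a leftmost path is due to den Hollander and dos Santos \cite{HS}, and was applied to these two models in \cite{AV}; Lemma~\ref{lem:dom} is a version of it. Instead of the patchwork construction of \cite{AV}, we use repeated coupling trials in an environment restarted from full occupancy. This scheme is close to the one that Mountford and Vares \cite{MVar} used for random walks driven by the contact process. Lemma~\ref{lem:durrett} is Durrett's \cite{Durrett}. The limiting equations in Section~\ref{sec:fast} are those of a boundary modified contact process, a model introduced by Durrett and Schinazi \cite{DS}. Formal series in the death rate are a standard tool in the physics literature; see for instance \cite{JD}.

\subsection{Overview}

Section~\ref{sec:prelim} collects facts about the classical process. Section~\ref{sec:lemmas} represents the interface as a walk in a contact-process environment and states two general results, whose proofs are given in Section~\ref{sec:proofs}. Theorems~\ref{thm:speed}--\ref{thm:fclt} are proved in Section~\ref{sec:barrier}, and Theorems~\ref{thm:multi}--\ref{thm:exp} in Section~\ref{sec:multi}. The positive constants $c,C$ may change from line to line, but never depend on the initial law.

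\section{Preliminaries on the contact process}\label{sec:prelim}

A graphical construction $\cH$ consists of independent Poisson processes of death marks (rate $\delta$ per site) and of arrows (rate $\lambda$ per ordered pair of neighbours). We call both of them \emph{marks}. An \emph{infection path} is a right-continuous path in $\Z$ that meets no death mark and jumps only along arrows. Let $\zeta^A_t$ be the set of sites reached at time $t$ by infection paths that start in $A$ at time $0$. Since arrows join neighbours and no two marks are simultaneous, the pointwise minimum and maximum of two infection paths are infection paths.

For finite $A$, let $\varphi(A)$ be the probability that $\zeta^A$ dies out, and let $\tau$ be the extinction time of $\zeta^{\{0\}}$. By self-duality, $\varphi(A)$ is the probability that $A$ is vacant under the upper invariant measure, and
\begin{equation}\label{eq:full}
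\PP(\zeta_t^\Z\cap A=\varnothing)\le\varphi(A).
\end{equation}
We use the following estimates from \cite[Chapter VI, Section 3]{Liggett}:
\begin{equation}\label{eq:exp}
\varphi(A)\le Ce^{-c|A|},\qquad \PP(t<\tau<\infty)\le Ce^{-ct}.
\end{equation}
For $\lambda\ge2\delta$, the upper invariant measure dominates the product measure of density $1-2\delta/\lambda$ \cite[Theorem 2.1]{LS}. In that case,
\begin{equation}\label{eq:LS}
\varphi(A)\le(2\delta/\lambda)^{|A|}.
\end{equation}

\begin{lemma}[\cite{Durrett}]\label{lem:durrett}
If $A\subset\N$ is infinite, then $\E[\min\zeta_t^A-\min\zeta_t^{A\cup\{0\}}]\ge1$.
\end{lemma}

\begin{proof}
The difference equals $(\min\zeta^A_t-\min\zeta^{\{0\}}_t)^+$, which is smallest when $A=\N$. For $A=\N$ its mean is $1$, by translation invariance.
\end{proof}

\begin{lemma}\label{lem:disc}
Let $A\subset\Z$ be random and independent of $\cH$, with $\PP(A\cap D=\varnothing)\le\varphi(D)$ for all finite $D$. Call $(x,t)$ a \emph{discrepancy} if $x\in\zeta_t^\Z\setminus\zeta_t^A$. For each $K$ there are $c,C$ such that, for all $x_0$ and $L$,
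\[
\PP\big(\text{there is a discrepancy with }t\ge L\text{ and }|x-x_0|\le K(t+1)\big)\le Ce^{-cL}.
\]
\end{lemma}

\begin{proof}
By duality, $\PP(x\notin\zeta^A_t)\le\E\varphi(\zeta_t^{\{x\}})=\PP(\tau<\infty)$, whereas $\PP(x\notin\zeta_t^\Z)=\PP(\tau\le t)$. So $(x,t)$ is a discrepancy with probability at most $Ce^{-ct}$. A discrepancy at $x$ persists while no mark involves $x$. By the strong Markov property, the probability of a discrepancy in $\{x\}\times[j,j+1]$ is therefore at most $C$ times that of a discrepancy at $(x,j+1)$. Now sum over $x$ and $j$.
\end{proof}

\section{Lemmas for interface processes}\label{sec:lemmas}

We treat three models together: the contact-and-barrier process (B), the multitype process (M), and the \emph{free edge} (F), which is the classical process with no obstacle. In each of them, $\eta_t$ denotes the population on the right (type $2$ in (M)). It is an infinite set with minimum $\ell_t$. Put $r_t=B_t$ in (B) and $r_t=\ell_t-1$ in (F), and let
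\[
I_t=(r_t,\ell_t),\qquad G_t=\ell_t-r_t,\qquad \cF_t=\sigma(I_u:u\le t).
\]
Note that $\cF_t$ records only the interface. In (M), each definition and statement about $\eta$ and $\ell$ is understood to include its mirror image, which concerns type $1$ and $r$ and uses an independent graphical construction $\cH^1$ with rates $(\lambda_1,\delta_1)$.

\subsection{Graphical construction}\label{sec:constr}

The \emph{environment} is the classical contact process $\zeta_t$ driven by $\cH$ and started from $\eta_0\cup(-\infty,\ell_0]$. The point $\ell_t$ moves by two rules.
\begin{itemize}
\item At an arrow from $\ell$ to $\ell-1$, it moves to $\ell-1$, unless the barrier or an individual of type $1$ is there.
\item At a death mark at $\ell$, or when the barrier steps onto $\ell$, it moves to the first point of $\zeta_t$ strictly to the right of $\ell$.
\end{itemize}
As in \cite{AV}, the barrier follows an independent \emph{flight plan}. This consists of left steps at rate $\rl$, and of attempted right steps at rate $\bar r=\max\{\rz,\ro\}$ with uniform labels in $[0,\bar r]$. An attempt is carried out if its label is at most $\ro$ when $G=1$, and at most $\rz$ otherwise.

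The interface jumps at bounded rate, so these rules define it for all times. We set
\begin{equation}\label{eq:rep}
\eta_t=\zeta_t\cap[\ell_t,\infty).
\end{equation}
Since $\ell_t\in\zeta_t$ at all times, arrows coming from the left of $\ell_t$ have no effect on $\eta_t$. Hence every mark acts on $\eta_t$ as the model prescribes. For the same reason, the environment to the left of $\ell_t$ may be changed at any time without affecting the process. For the Heaviside configuration we have $\zeta=\zeta^\Z$.

We will sometimes \emph{switch off the interaction} at a deterministic time $s\in[0,\infty]$. After time $s$ the two sides ignore each other: no birth is blocked by the obstacle, no particle is destroyed by the barrier, and the barrier always uses the rate $\rz$. Unless stated otherwise, $s=\infty$.

\subsection{Domination and admissible laws}

The first general result is proved in Section~\ref{sec:domproof}.

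\begin{lemma}[Domination]\label{lem:dom}
For any initial configuration, any switching time, any $t\ge0$ and any finite $A\subset\N$,
\[
\PP\big(\zeta^\Z_t\cap(\ell_t+A)=\varnothing\mid\cF_t\big)\le\varphi(A)\quad\text{a.s.}
\]
\end{lemma}

Let $m$ be an initial law under which $I_0$ is deterministic. We write $\PP_m$ for the law of the process, $g$ for the value of $G_0$, and $m_t$ for the conditional law of the configuration at time $t$ given $\cF_t$.

\begin{definition}
The law $m$ is \emph{dense} if $m(\eta\cap(\ell+A)=\varnothing)\le\varphi(A)$ for all finite $A\subset\N$. It is \emph{admissible} if $m_n$ is almost surely dense for every integer $n\ge0$ and every switching time $s\in\{0,1,\dots,\infty\}$.
\end{definition}

For a dense law, the initial environment satisfies the hypothesis of Lemma~\ref{lem:disc}. Admissibility consists of countably many conditions, so the Markov property and Lemma~\ref{lem:dom} give the following facts.
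\begin{itemize}
\item If $m$ is admissible, then so is $m_n$, almost surely.
\item From the Heaviside configuration, $m_t$ is almost surely admissible for every real $t\ge0$.
\item The law of $\eta$ under an admissible law is admissible for (F), as is seen by taking $s=0$.
\end{itemize}

\begin{lemma}[Increments]\label{lem:incr}
There are $\theta_0,K>0$ such that, for all admissible $m$ and all $n\in\N$, with or without interaction,
\[
\E_m\exp\Big(\theta_0\sup_{t\le n}\|I_t-I_0\|_1\Big)\le C^n,\qquad
\PP_m\Big(\sup_{t\le n}\|I_t-I_0\|_1>Kn\Big)\le e^{-n}.
\]
\end{lemma}

\begin{proof}
The second bound follows from the first, and by successive conditioning it suffices to prove the first for $n=1$. The number of steps of the barrier and the number of left steps of $\ell$ are dominated by Poisson variables. Let $D$ be the set of sites in $(\ell_0+k,\ell_0+2k]$ with no death mark during $[0,1]$. Then $\PP_m(D\cap\eta_0=\varnothing)\le\E\varphi(D)\le Ce^{-ck}$. If $D$ meets $\eta_0$ and the barrier makes at most $k$ steps, then $\ell_t\le\ell_0+2k$ for all $t\le1$.
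\end{proof}

We also note that for every $g$ there is $c(g)>0$ such that, from any configuration with $G_0\le g$,
\begin{equation}\label{eq:fe}
\PP\big(G_t=1\text{ for all }t\in[\tfrac12,1]\big)\ge c(g).
\end{equation}
Indeed, it suffices that arrows carry $\ell$ to $r_0+1$ before time $\frac12$, that no other mark involves $[r_0,\ell_0]$ before time $1$, and that the flight plan is empty until then.

\subsection{Limit theorems for confined interfaces}

Put $\kappa=\alpha+v$ in (B). In (M), put $\kappa=\alpha_1+\alpha_2>0$, the sum of the edge speeds of the two types. We call the model \emph{confined} if it is (F) or if $\kappa>0$. The second general result is proved in Sections~\ref{sec:memory}--\ref{sec:drift}.

\begin{proposition}\label{prop:main}
In a confined model there are $\theta>0$, $\mu\in\mathbb R$ and $\sigma\ge0$ such that the following hold for every admissible $m$.
\begin{enumerate}
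\item[(a)] $\sup_t\E_me^{\theta G_t}\le Ce^{\theta g}$. From the Heaviside configuration, the law of $G_t$ is within $Ce^{-c\sqrt t}$ of a limit law in total variation.
\item[(b)] The sequence $\E_m[\ell_n-\ell_0]-\mu n$ is bounded in absolute value by $Ce^{\theta g/2}$, and converges to a limit $h(m)$.
\item[(c)] $\mathrm{Var}_m(\ell_n)/n\to\sigma^2$, uniformly over admissible $m$ with a given $g$.
\item[(d)] $\ell_t/t\to\mu$ almost surely and in $L^1$. Except in (B) with all jump rates zero, $\sigma>0$ and $(\ell_{nt}-\mu nt)/\sqrt n\Rightarrow\sigma W_t$. The same statements hold for $r_t$ and $i_t$.
\end{enumerate}
\end{proposition}

In (F) we necessarily have $\mu=-\alpha$ and $\sigma=\sigma_{\mathrm e}$. We write $\bar h(m)$ for the function $h$ of model (F), evaluated at the law of $\eta$ under $m$. Since $g=1$ in (F), the function $\bar h$ is bounded.

\section{Contact-and-barrier process}\label{sec:barrier}

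We first write the size of the interface as the sum of a martingale, a linear drift, a bounded error, and an increasing process that is driven by contacts with the barrier. The three regimes are then read off from this decomposition.

\subsection{Martingale decomposition}

Let $\Lambda_t=\int_0^t\one\{G_u=1\}\,du$. From the jump rates of the barrier,
\begin{equation}\label{eq:comp}
B_t-vt-(\ro-\rz)\Lambda_t\quad\text{is a martingale.}
\end{equation}
For admissible $m$, define
\[
\chi(m)=\E_m[G_1+\bar h(m_1)]-g-\bar h(m)+\kappa .
\]

\begin{lemma}\label{lem:push}
For all jump rates, $(\lambda+\rz)\,\E_m\Lambda_1\le\chi(m)\le Ce^{-cg}$.
\end{lemma}

\begin{proof}
Let $\ell^{(s)}$ be the leftmost particle when the interaction is switched off at time $s$. We apply Proposition~\ref{prop:main}(b) for (F) to $m$ and to $m_1$. Together with \eqref{eq:comp}, this gives
\begin{equation}\label{eq:chi}
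\chi(m)=\lim_{n\to\infty}\E_m\big[\ell^{(1)}_n-\ell_n^{(0)}\big]-(\ro-\rz)\,\E_m\Lambda_1 .
\end{equation}

Say that the barrier \emph{intervenes} when it blocks a birth or destroys a particle. The number $J$ of interventions in $[0,1]$ has mean $(\lambda+\ro)\E_m\Lambda_1$. Let $\ell^{[j]}_n$ be the leftmost particle at time $n$ when only the first $\min\{j,J\}$ interventions are carried out. On $\{J<j\}$ we have $\ell_n^{[j]}=\ell_n^{[j-1]}$. On $\{J\ge j\}$, just after the $j$th intervention, population $[j]$ equals population $[j-1]$ with its leftmost particle removed, and afterwards both evolve freely. The strong Markov property and Lemma~\ref{lem:durrett} give $\E_m[\ell^{[j]}_n-\ell^{[j-1]}_n]\ge\PP_m(J\ge j)$. These differences are nonnegative, so we may sum over $j$:
\[
\E_m\big[\ell_n^{(1)}-\ell^{(0)}_n\big]\ge(\lambda+\ro)\,\E_m\Lambda_1 .
\]
With \eqref{eq:chi}, this proves the lower bound.

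For the upper bound, let $E$ be the event that $G$ takes the value $1$ during $[0,1]$. This is the same event for $s=0$ and $s=1$, and $\PP_m(E)\le Ce^{-cg}$ by Lemma~\ref{lem:incr}. Outside $E$ we have $\ell^{(1)}=\ell^{(0)}$ and $\Lambda_1=0$. Conditioning on the interface up to time $1$, we find for $s\in\{0,1\}$ that
\[
\big|\E_m[\ell_n^{(s)}-\ell_0+\alpha(n-1);E]\big|\le\E_m\big[|\ell_1^{(s)}-\ell_0|+C;E\big]\le C\,\PP_m(E)^{1/2}.
\]
Subtracting the two cases and using \eqref{eq:chi} completes the proof.
\end{proof}

Put $R_n=\sum_{j<n}\chi(m_j)$, which is nondecreasing in $n$. By the definition of $\chi$,
\begin{equation}\label{eq:doob}
G_n+\bar h(m_n)=G_0+\bar h(m_0)+M_n-\kappa n+R_n,
\end{equation}
where $M$ is an $(\cF_n)$-martingale with $M_0=0$. By Lemma~\ref{lem:incr}, the increments of $M$ have uniformly bounded conditional moments of every order. The same lemma and the Borel--Cantelli lemma give
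\begin{equation}\label{eq:osc}
\sup_{0\le u\le1}|G_{n+u}-G_n|=O(\log n)\quad\text{a.s.}
\end{equation}

\subsection{Proof of Theorems~\ref{thm:speed}, \ref{thm:size} and \ref{thm:fclt}}

Since $|B_t|$ is dominated by a Poisson process, almost sure convergence of $B_t/t$ implies convergence in $L^1$. We distinguish three cases according to the sign of $\kappa=\alpha+v$.

\paragraph{The case $\kappa>0$.} Proposition~\ref{prop:main} gives everything except the lower bound on $\mathbf B$. The limit $a=\lim_n\E\Lambda_n/n$ exists, because $G_t$ converges in law. Taking expectations in \eqref{eq:doob} gives $\E R_n/n\to\kappa$, so $a\le\kappa/(\lambda+\rz)$ by Lemma~\ref{lem:push}. By \eqref{eq:comp},
\[
\mathbf B+\alpha=\kappa+(\ro-\rz)a\ \ge\ \kappa-\rz a\ \ge\ \frac{\lambda\kappa}{\lambda+\rz}.
\]

\paragraph{The case $\kappa<0$.} We have $M_n/n\to0$ almost surely and $R_n\ge0$. By \eqref{eq:doob} and \eqref{eq:osc}, $G_t\to\infty$ almost surely. Hence, with probability tending to $1$ as the integer $s$ tends to infinity, the process coincides forever with the one switched off at time $s$. In the latter, given $\cF_s$, the barrier and the leftmost particle move independently after time $s$. The barrier is a random walk with drift $v$ and variance $\rz+\rl$ per unit time, and the leftmost particle is a free edge with an admissible initial law. All the claims follow from the limit theorems for random walks and Proposition~\ref{prop:main}(d) for (F).

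\paragraph{The case $\kappa=0$.} Let $M_j^*=\max_{i\le j}(-M_i)$. We claim that for $n\ge3$ and all $j\le n$,
\begin{equation}\label{eq:skor}
|R_j-M^*_j|\le\log^2n+C,\qquad |G_j-M_j-M_j^*|\le\log^2n+C .
\end{equation}
By \eqref{eq:doob}, $R_j\ge R_i\ge-M_i-C$ for all $i\le j$, so $R_j\ge M_j^*-C$. Conversely, let $i\le j$ be the last index with $G_i\le\log^2n$. Then $R_i\le\log^2n+M_j^*+C$ by \eqref{eq:doob}, and $R_j-R_i\le C+Cne^{-c\log^2n}\le C$ by Lemma~\ref{lem:push}. This proves the first bound, and the second follows from \eqref{eq:doob}.

Doob's inequality now gives $\E R_n\le C\sqrt n$. By Lemma~\ref{lem:push} and \eqref{eq:fe}, for every fixed $g_1$,
\begin{equation}\label{eq:rare}
\E\Lambda_n=O(\sqrt n),\qquad \E\,\#\{j<n:G_j\le g_1\}=O(\sqrt n).
\end{equation}
Since $\Lambda$ is monotone, the Borel--Cantelli lemma along powers of $2$ gives $\Lambda_t/t\to0$ almost surely. Hence $B_t/t\to v$, by \eqref{eq:comp}.

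Next we show that the predictable quadratic variation satisfies $\langle M\rangle_n/n\to\sigma_*^2$ in $L^1$. Let $\bar G$ be the size when the interaction is switched off at time $0$. By Proposition~\ref{prop:main}(b),(c) for (F), we have $\E_m[(\bar G_T-g)^2]=\sigma_*^2T+o(T)$, uniformly over admissible $m$. For a fixed integer $T$, Lemmas~\ref{lem:incr} and~\ref{lem:push} show that $G_T-\bar G_T$ and $R_T$ tend to $0$ in $L^2(\PP_m)$ as $g\to\infty$, again uniformly. Given $\eps>0$, we can therefore choose $T$, and then $g_1$, such that
\[
\Big|\E\big[\langle M\rangle_{j+T}-\langle M\rangle_j\mid\cF_j\big]-\sigma_*^2T\Big|\le\eps T\quad\text{on }\{G_j>g_1\}.
\]
The increments of $\langle M\rangle$ over consecutive blocks of length $T$ are bounded. Replacing each of them by its conditional expectation therefore changes $\langle M\rangle_n$ by $O(\sqrt n)$ in $L^2$. With \eqref{eq:rare}, we get $\limsup_n\E|\langle M\rangle_n/n-\sigma_*^2|\le\eps$.

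For a martingale whose increments have bounded fourth moments, this convergence implies $M_{\lfloor nt\rfloor}/\sqrt n\Rightarrow\sigma_*W_t$ \cite[Chapter 4]{HH}. By \eqref{eq:skor} and \eqref{eq:osc},
\[
G_{nt}/\sqrt n\ \Rightarrow\ \sigma_*\Big(W_t-\min_{u\le t}W_u\Big).
\]
By L\'evy's theorem, the limit has the law of $\sigma_*|W|$. \qed

\section{Multitype contact process}\label{sec:multi}

\subsection{Proof of Theorems~\ref{thm:multi} and \ref{thm:winner}}

Model (M) is always confined, so Theorem~\ref{thm:multi} follows from Proposition~\ref{prop:main}.

For Theorem~\ref{thm:winner}, construct the process from an arbitrary configuration by letting $\cH^1$ govern the births and deaths of type $1$, and $\cH$ those of type $2$. Each mark preserves the sitewise order given by $2<0<1$, so the construction is monotone (see also \cite{Stover}).

First start with type $1$ on $[-L,L]$ and type $2$ elsewhere. Let $\zeta^1$ and $\zeta^2$ be the one-type processes started from $\Z$ and driven by $\cH^1$ and $\cH$. With the same marks, run a Heaviside process whose interface $(r_t,\ell_t)$ starts at $(L,L+1)$, and a reflected one whose interface $(\ell_t',r_t')$ starts at $(-L-1,-L)$. By the argument given for \eqref{eq:rep}, as long as $r'$ has stayed strictly to the left of $r$, the sets of $1$'s and $2$'s of our process are
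\[
\zeta^1_t\cap[r'_t,r_t]\qquad\text{and}\qquad\zeta_t^2\cap\big((-\infty,\ell'_t]\cup[\ell_t,\infty)\big).
\]
Since $\mu>0$, we have $r_t\to\infty$ and $r'_t\to-\infty$. The law of $(r_t-L)_{t\ge0}$ does not depend on $L$, so $\PP(r'_t<0<r_t\text{ for all }t)\to1$ as $L\to\infty$. On this event, every finite window eventually contains no $2$'s, and its $1$'s are those of $\zeta^1_t$.

By monotonicity, the same conclusion holds from any configuration with type $1$ on $[-L,L]$, because the $1$'s are always contained in $\zeta^1_t$. Finally, each initial $1$ produces an interval of $2L+1$ sites of type $1$ at time $1$ if a suitable event of positive probability occurs among the marks within distance $L+1$. With infinitely many initial $1$'s, such an interval therefore exists almost surely, for every $L$. Apply the Markov property at time $1$ and let $L\to\infty$. \qed

\subsection{The limit of a fast species}\label{sec:fast}

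We now take the rates of Theorem~\ref{thm:exp} and start from the Heaviside configuration. Put $\eps'=\eps+\beta\eps^5$ and $\bar\eps=\max\{\eps,\eps'\}$, and assume that $\eps'>0$ and $\bar\eps\le1/6$. For finite $D,A\subset\N$, let $f_{D,A}$ be the indicator that $\ell-D$ contains no $1$ and $\ell+A$ contains no $2$.

For fixed $N$, choose times $t_k\to\infty$ along which the average of $\E f_{D,A}$ over $[0,t_k]$ converges for all $D,A$. Call the limit $u_N(D,A)$. Each $f_{D,A}$ changes value at bounded rate, so by Dynkin's formula the generator applied to $f_{D,A}$ has limiting average zero.

\begin{lemma}\label{lem:apriori}
For all $N$, we have $u_N(D,A)\le(2\eps)^{|A|}$ and $u_N(D,A)\le4(3\bar\eps)^{|D|}$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:dom} and \eqref{eq:LS}.

Let $(\pi_j)_{j\ge1}$ be the limit law of $G_t$. The size enters $[1,k]$ only from $k+1$, and does so at rate $\lambda_1+\lambda_2$. It leaves $[1,k]$ from $j\le k$ when one of the two extreme individuals dies and the $k-j$ sites behind it are vacant. By Lemma~\ref{lem:dom} and \eqref{eq:LS}, given $G_t=j$, the mean rate of this is at most $(\delta_1+\delta_2)(2\bar\eps)^{k-j}$. The two flows balance, and $\delta_1+\delta_2\le\bar\eps(\lambda_1+\lambda_2)$. Hence
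\[
\pi_{k+1}\le\bar\eps\sum_{j=1}^k\pi_j(2\bar\eps)^{k-j},
\]
and by induction $\pi_{k+1}\le(3\bar\eps)^k$. If $G=k+1$ and $\ell-D$ contains no $1$, then at least $|D|-k$ sites of $\ell-D$ lie strictly to the left of $r$. Using Lemma~\ref{lem:dom} once more,
\[
u_N(D,A)\le\sum_{k\ge0}(3\bar\eps)^k(2\bar\eps)^{(|D|-k)^+}\le4(3\bar\eps)^{|D|}.\qedhere
\]
\end{proof}

Let $u$ be any pointwise limit of $u_N$ along a sequence $N\to\infty$, and put $q(D)=u(D,\varnothing)$ and $p(A)=u(\varnothing,A)$. We write sets as strings of digits, so that $q(13)=q(\{1,3\})$. Let $\partial A$ be the list of sites of $\N\setminus A$ adjacent to $A$, where a site with two neighbours in $A$ is listed twice. Put $b(A)=|\partial A|$ and $b'(A)=b(A)+\one\{1\in A\}$.

\begin{lemma}\label{lem:eqs}
Along the chosen sequence,
\begin{equation}\label{eq:mu}
\mu_N\to\eps\Big(1+\sum_{k\ge1}p([1,k])\Big)-q(1).
\end{equation}
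Moreover, for every nonempty finite $A\subset\N$,
\begin{align}
(b(A)+\eps'|A|)\,q(A)&=\eps'\sum_{x\in A}q(A\setminus x)+\sum_{y\in\partial A}q(A\cup y),\label{eq:Q}\\
(b'(A)+\eps|A|)\,p(A)&=\eps\sum_{x\in A}p(A\setminus x)+\sum_{y\in\partial A}p(A\cup y)+\eps S(A),\label{eq:P}
\end{align}
where, with the convention that $p(A-1)=0$ if $1\in A$,
\begin{align*}
S(A)={}&\frac{q(1)}\eps\big[p(A-1)-p(A)\big]-p(A)\\
&+\sum_{k\ge1}\Big[p\big([1,k-1]\cup(A+k)\big)-p\big([1,k]\cup(A+k)\big)\Big].
\end{align*}
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the generator of the contact process $(D_t)$ on the half-line $\N$ with rates $(1,\eps')$, acting on functions of a finite set $D$. Transitions of type $1$ leave $\ell$ and the $2$'s unchanged, and they form a contact process on $(-\infty,\ell-1]$. By duality, their contribution to the generator applied to $f_{D,A}$ is $N(\mathcal Lf_{\cdot,A})(D)$. Transitions of type $2$ change $f_{D,A}$ at rate at most $3|A|+2$. Thus $|\mathcal Lu_N(\cdot,A)|\le(3|A|+2)/N$, and so $\mathcal Lu(\cdot,A)=0$. For $A=\varnothing$ this is \eqref{eq:Q}.

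For general $A$, it follows that $u(D_t,A)$ is a bounded martingale. Almost surely, $D_t$ either dies out or satisfies $|D_t|\to\infty$, since from sets of bounded size the probability of dying out in unit time is bounded below. By Lemma~\ref{lem:apriori}, $u(D,A)$ equals $p(A)$ times the extinction probability from $D$. Therefore
\begin{equation}\label{eq:factor}
u(D,A)=q(D)\,p(A).
\end{equation}

The function $f_{\varnothing,A}$ is affected only by transitions of type $2$. Those that keep $\ell$ fixed give all the terms of \eqref{eq:P} except $\eps S(A)$; the extra unit in $b'(A)$ accounts for births from $\ell$. The point $\ell$ steps left at rate $f_{\{1\},\varnothing}$, and by \eqref{eq:factor} this contributes $q(1)[p(A-1)-p(A)]$. It jumps $k$ sites to the right at rate $\eps(f_{\varnothing,[1,k-1]}-f_{\varnothing,[1,k]})$, which gives the rest of $\eps S(A)$. The same jump rates give
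\[
\mu_N=\eps\Big(1+\sum_{k\ge1}u_N(\varnothing,[1,k])\Big)-u_N(\{1\},\varnothing),
\]
and hence \eqref{eq:mu}. All limits may be taken inside the sums over $k$, because $\E f_{\varnothing,A}\le(2\eps)^{|A|}$ at all times.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exp}}

In this section, the constants in $O(\cdot)$ do not depend on $\eps$ or on the limit point $u$. We claim that there are coefficients $q_j(A)$ and $p_j(A)$ such that, for every $J\ge0$,
\[
q(A)=\sum_{j<J}q_j(A)\,\eps'^{\,|A|+j}+O(\eps^{|A|+J}),\qquad
p(A)=\sum_{j<J}p_j(A)\,\eps^{|A|+j}+O(\eps^{|A|+J}).
\]
For $J=0$ this is Lemma~\ref{lem:apriori}. We proceed by induction on $J$ and, for fixed $J$, on $|A|$, starting from $q(\varnothing)=p(\varnothing)=1$. To obtain $J$ terms of $b(A)q(A)$ from \eqref{eq:Q}, we need $J$ terms of each $q(A\setminus x)$, but only $J-1$ terms of $q(A)$ and $q(A\cup y)$. This proves the claim for $q$.

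The same argument then applies to \eqref{eq:P}. Indeed, $q(1)/\eps$ has an expansion in $\eps$, all sets appearing in $S(A)$ have at least $|A|$ elements, and the $k$th term of the series is at most $(2\eps)^{|A|+k-1}$. Writing $S_j(A)$ for the coefficient of $\eps^{|A|+j}$ in $S(A)$, we obtain
\begin{align}
b(A)\,q_j(A)&=\sum_{x\in A}q_j(A\setminus x)-|A|\,q_{j-1}(A)+\sum_{y\in\partial A}q_{j-1}(A\cup y),\label{eq:Qrec}\\
b'(A)\,p_j(A)&=\sum_{x\in A}p_j(A\setminus x)-|A|\,p_{j-1}(A)+\sum_{y\in\partial A}p_{j-1}(A\cup y)+S_{j-1}(A).\label{eq:Prec}
\end{align}
Here $q_j(\varnothing)=p_j(\varnothing)=\one\{j=0\}$, and terms with index $-1$ vanish.

\paragraph{Leading coefficients.} Let $c_0=d_0=1$, and define $2c_n=\sum_{i+j=n-1}c_ic_j$ and $d_n=\sum_{i+j=n-1}d_ic_j$. Then
\[
(c_1,\dots,c_4)=\big(\tfrac12,\tfrac12,\tfrac58,\tfrac78\big),\qquad
(d_1,\dots,d_5)=\big(1,\tfrac32,\tfrac52,\tfrac{35}8,\tfrac{63}8\big).
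\]
For $j=0$, the recursions are solved by products over the maximal intervals of $A$. In $p_0(A)$, an interval of length $n$ contributes $c_n$. In $q_0(A)$, it contributes $d_n$ if it contains $1$, and $c_n$ otherwise.

\paragraph{The coefficients of $q$.} Each entry below shows the three terms on the right of \eqref{eq:Qrec}, divided by $b(A)$.
{\small
\begin{align*}
q_1(1)&=0-1+\tfrac32=\tfrac12, & q_1(2)&=(0-\tfrac12+2)/2=\tfrac34,\\
q_1(3)=q_1(4)&=(0-\tfrac12+1)/2=\tfrac14, & q_1(12)&=\tfrac54-3+\tfrac52=\tfrac34,\\
q_1(13)&=(\tfrac34-1+\tfrac{11}2)/3=\tfrac74, & q_1(14)&=(\tfrac34-1+\tfrac74)/3=\tfrac12,\\
q_1(23)&=(1-1+\tfrac{25}8)/2=\tfrac{25}{16}, & q_1(24)&=(1-\tfrac12+\tfrac94)/4=\tfrac{11}{16},\\
q_1(34)&=(\tfrac12-1+\tfrac54)/2=\tfrac38, & q_1(123)&=\tfrac{65}{16}-\tfrac{15}2+\tfrac{35}8=\tfrac{15}{16},\\
q_1(124)&=(\tfrac{31}{16}-\tfrac94+\tfrac{19}2)/3=\tfrac{49}{16}, & q_1(134)&=(\tfrac{21}8-\tfrac32+\tfrac{75}8)/3=\tfrac72,\\
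q_1(234)&=(\tfrac{21}8-\tfrac{15}8+\tfrac{21}4)/2=3, & q_1(1234)&=\tfrac{21}2-\tfrac{35}2+\tfrac{63}8=\tfrac78,\\[4pt]
q_2(1)&=0-\tfrac12+\tfrac34=\tfrac14, & q_2(2)&=(0-\tfrac34+\tfrac{37}{16})/2=\tfrac{25}{32},\\
q_2(3)&=(0-\tfrac14+\tfrac{31}{16})/2=\tfrac{27}{32}, & q_2(12)&=\tfrac{33}{32}-\tfrac32+\tfrac{15}{16}=\tfrac{15}{32},\\
q_2(13)&=(\tfrac{35}{32}-\tfrac72+\tfrac{43}8)/3=\tfrac{95}{96}, & q_2(23)&=(\tfrac{13}8-\tfrac{25}8+\tfrac{63}{16})/2=\tfrac{39}{32},\\
q_2(123)&=\tfrac{257}{96}-\tfrac{45}{16}+\tfrac78=\tfrac{71}{96},\\[4pt]
q_3(1)&=0-\tfrac14+\tfrac{15}{32}=\tfrac7{32}, & q_3(2)&=(0-\tfrac{25}{32}+\tfrac{27}{16})/2=\tfrac{29}{64},\\
q_3(12)&=\tfrac{43}{64}-\tfrac{15}{16}+\tfrac{71}{96}=\tfrac{91}{192}, & q_4(1)&=0-\tfrac7{32}+\tfrac{91}{192}=\tfrac{49}{192}.
\end{align*}}%
Since $\eps'=\eps+\beta\eps^5$, this gives
\begin{equation}\label{eq:q1}
\frac{q(1)}\eps=1+\frac\eps2+\frac{\eps^2}4+\frac{7\eps^3}{32}+\Big(\frac{49}{192}+\beta\Big)\eps^4+O(\eps^5).
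\end{equation}

\paragraph{The coefficients of $p$.} Since $p_0$ is translation invariant, $S_0(A)=-p_0(A)\one\{1\in A\}$. Showing the four terms of \eqref{eq:Prec} in the same way,
{\small
\begin{align*}
p_1(1)&=(0-\tfrac12+\tfrac12-\tfrac12)/2=-\tfrac14, & p_1(2)=p_1(3)&=(0-\tfrac12+1+0)/2=\tfrac14,\\
p_1(12)&=(0-1+\tfrac58-\tfrac12)/2=-\tfrac7{16}, & p_1(13)&=(0-\tfrac12+\tfrac32-\tfrac14)/4=\tfrac3{16},\\
p_1(23)&=(\tfrac12-1+\tfrac54+0)/2=\tfrac38, & p_1(123)&=(\tfrac18-\tfrac{15}8+\tfrac78-\tfrac58)/2=-\tfrac34 .
\end{align*}}%
By \eqref{eq:q1},
\begin{align*}
S_1(A)={}&p_1(A-1)-2p_1(A)+p_1(A+1)+\tfrac12\big[p_0(A-1)-p_0(A)\big]\\
&-p_0\big(\{1\}\cup(A+1)\big)+p_0\big(\{1\}\cup(A+2)\big).
\end{align*}
Thus $S_1(1)=\frac14$, $S_1(2)=-\frac12$ and $S_1(12)=\frac58$, and
\begin{gather*}
p_2(1)=(0+\tfrac14-\tfrac7{16}+\tfrac14)/2=\tfrac1{32},\qquad
p_2(2)=(0-\tfrac14-\tfrac1{16}-\tfrac12)/2=-\tfrac{13}{32},\\
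p_2(12)=(-\tfrac38+\tfrac78-\tfrac34+\tfrac58)/2=\tfrac3{16}.
\end{gather*}
Finally,
\begin{align*}
S_2(1)={}&-2p_2(1)+p_2(2)-\tfrac12p_1(1)-\tfrac14p_0(1)\\
&-p_1(12)+p_1(13)-p_0(123)+p_0(124)=-\tfrac7{32},
\end{align*}
so that $p_3(1)=(0-\frac1{32}+\frac3{16}-\frac7{32})/2=-\frac1{32}$. Therefore
\begin{align*}
1+\sum_{k\ge1}p([1,k])
={}&1+\tfrac12\eps+\big(-\tfrac14+\tfrac12\big)\eps^2+\big(\tfrac1{32}-\tfrac7{16}+\tfrac58\big)\eps^3\\
&+\big(-\tfrac1{32}+\tfrac3{16}-\tfrac34+\tfrac78\big)\eps^4+O(\eps^5)\\
={}&1+\frac\eps2+\frac{\eps^2}4+\frac{7\eps^3}{32}+\frac{54}{192}\,\eps^4+O(\eps^5).
\end{align*}
This agrees with \eqref{eq:q1} up to order $\eps^3$. By \eqref{eq:mu}, the limit of $\mu_N$ along the chosen sequence is $(\frac5{192}-\beta)\eps^5+O(\eps^6)$. Every sequence $N\to\infty$ has a subsequence along which $u_N$ converges, so the theorem follows. \qed

\section{Proofs of Lemma~\ref{lem:dom} and Proposition~\ref{prop:main}}\label{sec:proofs}

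\subsection{Proof of Lemma~\ref{lem:dom}}\label{sec:domproof}

We condition throughout on the flight plan in (B), and on $\cH^1$ in (M). The interface is then a function of $\cH$.

\emph{The leftmost path.} Consider the infection paths $\gamma$ on $[0,t]$ with $\gamma(0)\in\eta_0$, $\gamma(t)=\ell_t$, and $\gamma(u)\ge\ell_u$ for all $u$. The ancestral line of the particle at $(\ell_t,t)$ is such a path. Almost surely there are finitely many of them, and the family is closed under pointwise minima. Let $\Gamma$ be its smallest element. For a path $\gamma$, say that a mark at time $u$ lies in $\mathrm{Left}(\gamma)$ if all the sites it involves are at most $\max\{\gamma(u-),\gamma(u)\}$.

\emph{Stability.} We claim that changing the marks outside $\mathrm{Left}(\Gamma)$ changes neither $(I_u)_{u\le t}$ nor $\Gamma$. Such a change preserves the set of infection paths lying weakly to the left of $\Gamma$. By taking minima with $\Gamma$, we see that these paths determine $\zeta_u\cap(-\infty,\Gamma(u)]$ for every $u\le t$. At time $u$, the rules for $\ell$ use only marks at sites at most $\ell_{u-}\le\Gamma(u-)$, and the environment at sites at most $\ell_u\le\Gamma(u)$. The rules for $r$ depend on $\cH$ only through $\ell$. By induction over the jumps, the interface is unchanged. Hence $\Gamma$ is still the smallest path of the family.

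\emph{Resampling.} Let $\cH'$ be an independent copy of $\cH$. Let $\cH^*$ consist of the marks of $\cH$ in $\mathrm{Left}(\Gamma)$ and the marks of $\cH'$ outside it. We claim that $\cH^*$ has the law of $\cH$. Condition on the superposition of $\cH$ and $\cH'$. Its marks are assigned to $\cH$ or $\cH'$ by independent fair coins, and $\Gamma$ has countably many possible values. For each such value $\gamma$, reversing all the coins outside $\mathrm{Left}(\gamma)$ is a measure-preserving involution. By stability, it maps the event $\{\Gamma=\gamma\}$ onto itself. Summing over $\gamma$, we see that reversing the coins outside $\mathrm{Left}(\Gamma)$ preserves the measure, which proves the claim.

\emph{Conclusion.} Let $\gamma'$ be an infection path of $\cH'$ on $[0,t]$. Then $\max\{\Gamma,\gamma'\}$ is an infection path of $\cH^*$. Indeed, it sees the marks of $\cH$ while it follows $\Gamma$. It sees those of $\cH'$ while it is strictly to the right of $\Gamma$, including any arrow by which it leaves or joins $\Gamma$. As $\Gamma(t)=\ell_t$, it follows that
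\[
\zeta_t^\Z[\cH']\cap(\ell_t,\infty)\subset\zeta^\Z_t[\cH^*].
\]
The interface on $[0,t]$ is the same for $\cH$ and $\cH^*$, and it is independent of $\cH'$. So for $E\in\cF_t$,
\begin{align*}
\PP\big(E,\ \zeta_t^\Z[\cH]\cap(\ell_t+A)=\varnothing\big)
&=\PP\big(E,\ \zeta_t^\Z[\cH^*]\cap(\ell_t+A)=\varnothing\big)\\
&\le\PP\big(E,\ \zeta_t^\Z[\cH']\cap(\ell_t+A)=\varnothing\big)\le\PP(E)\,\varphi(A),
\end{align*}
where the last step uses \eqref{eq:full}. \qed

\subsection{Loss of memory}\label{sec:memory}

In this subsection and the next, we assume the following drift condition: there are $T\in\N$, $\theta\in(0,\theta_0]$, $\rho\in(0,1)$ and $C_1>0$ such that
\begin{equation}\label{eq:drift}
\E_me^{\theta G_T}\le\rho\,e^{\theta g}+C_1\quad\text{for all admissible }m.
\end{equation}
This is trivial in (F). In Section~\ref{sec:drift} we use the resulting conclusions for (F) to verify it in the other confined models. Iterating \eqref{eq:drift} and using Lemma~\ref{lem:incr}, we get
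\begin{equation}\label{eq:tight}
\sup_t\E_me^{\theta G_t}\le Ce^{\theta g}.
\end{equation}

\begin{lemma}\label{lem:occ}
There is $g_0$ such that, for all admissible $m$ and all integers $a\ge0$ and $k\ge1$,
\[
\PP_m\big(\#\{0\le j<k:G_{a+jT}>g_0\}\ge k/2\big)\le Ce^{\theta g-ck}.
\]
\end{lemma}

\begin{proof}
Put $\rho_1=(1+\rho)/2$, $w=e^{\theta g_0}$ and $V_j=e^{\theta G_{a+jT}}+w$. By \eqref{eq:drift},
\[
\E_m[V_{j+1}\mid\cF_{a+jT}]\le\rho_1^{\one\{G_{a+jT}>g_0\}}\,(1+2C_1/w)\,V_j .
\]
Dividing $V_j$ by the accumulated factors gives a supermartingale. Since $V_k\ge1$, the probability in question is at most $\rho_1^{k/2}(1+2C_1/w)^k\,\E_mV_0$. Take $g_0$ large and use \eqref{eq:tight}.
\end{proof}

From now on, ``marks'' includes the flight plan and the marks of $\cH^1$.

\begin{lemma}\label{lem:trial}
Run a process with a dense initial law and $I_0=(0,1)$, together with the Heaviside process, using the same marks. Let $\tau^*$ be the first time their interfaces differ. Then $\PP(L\le\tau^*<\infty)\le Ce^{-cL}$. Moreover, there is an event $E$ of positive probability, which depends only on the marks and is the same for all dense laws, such that $\PP(\tau^*<\infty\mid E)\le1/4$.
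\end{lemma}

\begin{proof}
At time $\tau^*$, an endpoint of the Heaviside interface jumps onto a discrepancy. So if $L\le\tau^*<\infty$, then either the Heaviside interface satisfies $\|I_t-I_0\|_1>K(t+1)$ for some $t\ge L$, or the event in Lemma~\ref{lem:disc} occurs. Lemmas~\ref{lem:incr} and~\ref{lem:disc} give the first claim.

In (F), following Kuczek \cite{Kuczek}, let $E$ be the event that $\zeta^{\{1\}}$ survives. On $E$, both leftmost particles equal $\min\zeta_t^{\{1\}}$ at all times, so $\tau^*=\infty$.

In (B) and (M), fix $J\in\N$ and let $E$ be the event that the Heaviside interface does not move during $[0,J]$. This means that in this period $\cH$ has no death mark at $1$, and that $\cH^1$ has no death mark at $0$ in (M), or that the flight plan produces no step from the state $G=1$ in (B). Thus $\PP(E)>0$, and $\tau^*\ge J$ on $E$. We check that the two estimates above, with $L=J$, hold conditionally on $E$ with constants independent of $J$.

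The displacement estimate holds because $E$ is an atom of $\cF_J$ for the Heaviside process, so the conditional law at time $J$ is admissible. For the discrepancy estimate, note that conditioning $\cH$ on $E$ amounts to erasing the death marks on $\{1\}\times[0,J]$. Suppose that $(x,t)$ is a discrepancy after the erasure. Since site $1$ is initially occupied, an infection path from time $0$ to $(x,t)$ cannot touch $\{1\}\times[0,J]$, so it was present before the erasure. As erasing death marks only adds paths, $(x,t)$ was already a discrepancy.

Hence $\PP(\tau^*<\infty\mid E)\le Ce^{-cJ}$, and we take $J$ large.
\end{proof}

Let $\Theta_t=(r_{t+u}-\ell_t,\ \ell_{t+u}-\ell_t)_{u\ge0}$ be the future of the interface, seen from $\ell_t$.

\begin{lemma}\label{lem:memory}
If $m,m'$ are admissible, with initial sizes $g,g'$, then for all $n\in\N$,
\[
\big\|\PP_m(\Theta_n\in\cdot)-\PP_{m'}(\Theta_n\in\cdot)\big\|_{\mathrm{TV}}\le C\big(e^{\theta g}+e^{\theta g'}\big)e^{-c\sqrt n}.
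\]
\end{lemma}

\begin{proof}
Let $L$ be a multiple of $T$, and write $\Delta$ for any bound of the form $C(e^{\theta g}+e^{\theta g'})e^{-cL}$.

\emph{The coupling.} We divide time into rounds of length $3L$. In a round that starts at time $a$, the two processes first use independent marks. Let $S$ be the first time of the form $a+L+jT$, with $0\le j<L/T$, at which both sizes are at most $g_0$. If $S$ exists and both sizes equal $1$ at time $S+1$, a \emph{trial} begins. From then on the two processes use the same marks, translated so that their interfaces are aligned, and we start a Heaviside process at the common interface with these marks.

The round \emph{succeeds} if a trial begins and the three interfaces agree until time $a+3L$. In that case the common marks are used forever. Otherwise a new round starts. Each of the two processes, together with its own marks, has the correct law.

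Fix a round, starting at time $a$, and let $U$ be the event that no earlier round has succeeded. We will show that, for a constant $p_*>0$,
\begin{equation}\label{eq:round}
\begin{gathered}
\PP(U,\text{ the round succeeds})\ge p_*\PP(U)-\Delta,\\
\PP(U,\text{ the round succeeds, the interfaces separate later})\le\Delta .
\end{gathered}
\end{equation}
Neither event changes if we let a trial of this round continue forever, so we assume that it does.

\emph{Replacing the environments.} For each process, restart the environment at time $a$ from $\eta_a\cup(-\infty,\ell_a]$. Let $\hat\zeta$ be the contact process started from $\Z$ at time $a$, with the marks of that process. Consider the following events:
\begin{enumerate}
\item[(i)] the size exceeds $g_0$ at half or more of the candidate times for $S$;
\item[(ii)] $\|I_{a+t}-I_a\|_1>K(t+1)$ for some $t\ge L$;
\item[(iii)] the environment differs from $\hat\zeta$ at some $(x,a+t)$ with $t\ge L$ and $|x-\ell_a|\le K(t+1)$.
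\end{enumerate}
Each of them concerns a single process, whose law at time $a$ is a mixture of admissible laws. By Lemmas~\ref{lem:occ}, \ref{lem:incr} and~\ref{lem:disc}, the probability that one of them occurs for one of the processes is at most $\Delta$. If $U$ occurs and none of them does, then $S$ exists. In that case, replacing each environment by the corresponding $\hat\zeta$ at the start of the trial does not alter the interfaces at any time.

\emph{The trial.} By \eqref{eq:fe}, given that $U$ occurs and $S$ exists, a trial begins with probability at least $c(g_0)^2$. Condition on the entire past up to time $a$. Until the trial begins, the two processes evolve independently from deterministic configurations. The event that it begins at a given integer time is determined by the two interface paths up to that time. So by Lemma~\ref{lem:dom}, conditionally also on these paths, each of the two replaced configurations has a dense law.

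By Lemma~\ref{lem:trial}, both replaced processes follow the Heaviside interface forever with conditional probability at least $\PP(E)/2$. The probability that one of them follows it for time $L$, but not forever, is at most $Ce^{-cL}$. Since a trial begins at least $L$ time units before the end of the round, this proves \eqref{eq:round} with $p_*=c(g_0)^2\PP(E)/2$.

Applying \eqref{eq:round} to the first $L$ rounds, we see that for $n\ge3L^2$ the two copies of $\Theta_n$ differ with probability at most $(1-p_*)^L+2L\Delta$. It remains to take $L$ of order $\sqrt n$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main} under the drift condition}

Apply Lemma~\ref{lem:memory} to the Heaviside configuration and to its conditional law $m_t$, and average using \eqref{eq:tight}. This shows that the laws of $\Theta_n$ and $\Theta_{n+t}$ are within $Ce^{-c\sqrt n}$ of each other, for all real $t\ge0$. So the law of $\Theta_t$ converges in total variation to some $Q$, and for all admissible $m$,
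\begin{equation}\label{eq:conv}
\|\PP_m(\Theta_n\in\cdot)-Q\|_{\mathrm{TV}}\le Ce^{\theta g-c\sqrt n}.
\end{equation}
Together with \eqref{eq:tight}, this proves (a).

The increments $Y_j=\ell_j-\ell_{j-1}$ have uniformly bounded exponential moments under $\PP_m$, and hence also under $Q$. Put $\mu=\E_QY_1$. By \eqref{eq:conv} and the Cauchy--Schwarz inequality, $|\E_mY_j-\mu|\le Ce^{\theta g/2-c\sqrt j}$. Summing over $j$ proves (b).

Let $\psi(n)$ be the strong mixing coefficient of $(Y_j)$. That is, $\psi(n)$ is the supremum of $|\PP_m(E\cap E')-\PP_m(E)\PP_m(E')|$ over all $k$, all $E\in\sigma(Y_j:j\le k)$ and all $E'\in\sigma(Y_j:j\ge k+n)$. Applying \eqref{eq:conv} to $m_k$ and using \eqref{eq:tight}, we obtain $\psi(n)\le Ce^{\theta g-c\sqrt n}$. The covariance inequality for strongly mixing sequences \cite[Appendix III]{HH} states that
\[
|\mathrm{Cov}_m(Y_j,Y_{j+n})|\le8\,\psi(n)^{1/2}\,\|Y_j\|_4\,\|Y_{j+n}\|_4 .
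\]
By \eqref{eq:conv}, this covariance tends to $\mathrm{Cov}_Q(Y_1,Y_{1+n})$ as $j\to\infty$, uniformly over $m$ with a given $g$. This proves (c), with $\sigma^2=\mathrm{Var}_Q(Y_1)+2\sum_{n\ge1}\mathrm{Cov}_Q(Y_1,Y_{1+n})$.

We turn to (d). By (b) and (c), $\ell_n/n\to\mu$ in $L^2$, and almost surely along the squares $n=j^2$. By Lemma~\ref{lem:incr}, the displacement between times $j^2$ and $(j+1)^2$ is $O(j)$, both almost surely and in $L^1$. This gives the law of large numbers.

To prove that $\sigma>0$, we first claim that for each $k\in\N$ the event $\{G_1=1,\ |Y_1|=k\}$ has probability bounded below over all configurations with $G_0=1$. We prescribe finitely many marks near the interface and forbid all others there. In (F), and in (B) with $\rl>0$, let the interface make $k$ steps to the left. In the remaining cases, let the population first fill $[\ell_0,\ell_0+k]$. In (M), and in (B) with $\rz>0$, let death marks then empty $[\ell_0,\ell_0+k-1]$, and let $r$ advance $k$ steps. If only $\ro$ is positive, let the barrier advance by destroying $k$ particles. This proves the claim.

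Now start from the Heaviside configuration. By (b), $X_n=\ell_n-\mu n+h(m_n)$ is an $(\cF_n)$-martingale, and $|h(m_n)|\le C$ on $\{G_n=1\}$. By \eqref{eq:tight} and \eqref{eq:fe}, $\inf_n\PP(G_n=1)>0$. Taking $k$ large in the claim, we get $\inf_n\PP(|X_{n+1}-X_n|\ge1)>0$, and hence $\mathrm{Var}(X_n)\ge cn$. By (a) and (b), $h(m_n)$ is bounded in $L^2$. Therefore $\sigma>0$.

Herrndorf's theorem \cite[Corollary 1]{Herrndorf} gives the invariance principle for the partial sums of a centred, not necessarily stationary, sequence under three conditions: the fourth moments are bounded, $\sum_n\psi(n)^{1/2}<\infty$, and the variance of the $n$th partial sum is asymptotic to $\sigma^2n$ with $\sigma>0$. We have verified these for $(Y_j-\E_mY_j)$. By (b) we may centre by $\mu$, and by Lemma~\ref{lem:incr} we may pass to continuous time. Finally, (a) and Lemma~\ref{lem:incr} give $\sup_{t\le n}G_t=O(\log n)$ almost surely, so the conclusions extend to $r_t$ and $i_t$. \qed

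\subsection{Verification of the drift condition}\label{sec:drift}

Proposition~\ref{prop:main} is now proved for (F). Consider (M), or (B) with $\kappa>0$, and let $\bar G$ be the size when the interaction is switched off at time $0$. By part (b) for (F),
\[
|\E_m[\bar G_T-g]+\kappa T|\le C\quad\text{for all admissible }m\text{ and all }T\in\N .
\]
Fix $T$ so large that $\E_m[\bar G_T-g]\le-2$ for all such $m$. The processes $G$ and $\bar G$ agree until they reach $1$. By Lemma~\ref{lem:incr}, this happens before time $T$ with probability tending to $0$ as $g\to\infty$, uniformly in $m$. The same lemma bounds the exponential moments of $G_T-g$ and $\bar G_T-g$ uniformly. So there is $g_1$ such that $\E_m[G_T-g]\le-1$ whenever $g\ge g_1$.

A second-order Taylor expansion now gives a $\theta\in(0,\min\{\theta_0,1\}]$ such that $\E_me^{\theta(G_T-g)}\le1-\theta/2$ whenever $g\ge g_1$. For $g<g_1$, the quantity $\E_me^{\theta G_T}$ is bounded by Lemma~\ref{lem:incr}. This proves \eqref{eq:drift} and completes the proof of Proposition~\ref{prop:main}. \qed

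\end{document}
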